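\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rmk}[lemma]{Remark}
\newtheorem*{mainprop}{Main Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\HH{\mathbb{H}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}

\begin{document}

\title{Analyticity and exponential decay at non-zero frequency
for random band operators in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study averaged products of Green functions of Gaussian band operators on $\Z^d$ at two
distinct real energies, including the retarded--advanced products which govern transport.
We prove that they continue analytically across the real axis and cluster exponentially,
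uniformly in the volume. This holds for every dimension, band width and pair of energies,
and for arbitrarily weak disorder. In particular, the Kubo conductivity is finite at every
non-zero frequency, and is real analytic in the frequency and the Fermi energy.

The proof has two steps. A factorisation of the Gaussian entries gives the two Green functions
separate random potentials. The law of these potentials is then replaced, up to a very small
error, by a probability measure on absorbing potentials.
\end{abstract}

\section{Introduction}

Many questions about random operators are questions about lattice models with a complex action.

The basic example is a Hermitian band operator $H$ on $\Z^d$, with independent centred Gaussian
entries of variance $J_{xy}$. Let $G(z)=(H-z)^{-1}$. The averaged motion of a particle with
Hamiltonian $H$ is described by
\begin{equation}\label{eq:RA}
\E\, G_{xy}(E_1+i0)\,G_{yx}(E_2-i0)~.
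\end{equation}
The supersymmetric formalism (see Efetov \cite{Ef} and Spencer \cite{Sp}) turns \eqref{eq:RA}
into a correlation function of a field of $4\times4$ supermatrices, with formal action
\begin{equation}\label{eq:action}
\frac12\sum_{x,y}(J^{-1})_{xy}\operatorname{Str}\Phi_x\Phi_y
+\sum_x\operatorname{Str}\log(\widehat E-\Phi_x)~,
\end{equation}
where $\widehat E$ is diagonal with entries $E_1+i0$ and $E_2-i0$. When the frequency
$\omega=E_1-E_2$ vanishes, \eqref{eq:action} has a continuous symmetry, and the Anderson
transition is a phase transition of this model. A frequency $\omega\ne0$ breaks the symmetry, as
a magnetic field does in a ferromagnet. By analogy with the Lee--Yang theorem \cite{LY}, one
expects that the correlations are then analytic and decay exponentially, whatever the spectral
type of $H$. But a real frequency contributes oscillation rather than damping, and no positivity
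is available.

Disertori and Sodin \cite{DS} proposed to approach such models in one dimension by deforming the
contour and studying a non-self-adjoint transfer operator semi-classically, and they proved
exponential decay of correlations in a scalar toy model. The average of a single Green function,
for which there is no such non-compact symmetry, was controlled at large band width by
M.~and T.~Shcherbina \cite{SS1} and by Disertori, Lohmann and Sodin \cite{DLS} for $d=1$, by
Disertori and Lager \cite{DL} for $d=2$, and by Disertori, Pinson and Spencer \cite{DPS} for
$d=3$; see also \cite{CFGK}. Much is now known about two Green functions when the band width
grows with the size of the system; see for example \cite{SS2,YY,DYYY,GR}.

For a fixed operator in infinite volume and $d\ge2$, the regularity results that we know of,
beyond Wegner's bound \cite{We}, rely on a large parameter, on localisation, or on a special law
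such as the Cauchy law. For the density of states of the Anderson model we refer to
\cite{CFS,DKM,KK}. The work closest to ours is that of Bellissard and Hislop \cite{BH}, who proved
that the correlation functions of the Anderson model are analytic for separated energies when the
disorder is strong. In general the ac conductivity has been constructed only as a measure in the
frequency, by Klein, Lenoble and M\"uller \cite{KLM}. The question whether the underlying
current--current correlation measure has a density is discussed in \cite{CGH}.

\vspace{2mm}\noindent
We prove the expected analyticity and exponential clustering at all $\omega\neq0$, for Gaussian
band operators of finite range in any dimension (Theorem~\ref{thm:main}). There is no large or
small parameter, and nothing is assumed about the spectrum. The entries need not be centred, so
the result covers the lattice Laplacian with an arbitrarily weak Gaussian perturbation of its
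diagonal and off-diagonal entries. It follows that the ac conductivity is a real analytic function
of the frequency $\omega>0$ and of the Fermi energy (Theorem~\ref{thm:appl}). Thus it has no
singularity at a mobility edge.

\vspace{2mm}\noindent
To explain the method, recall Lloyd's observation \cite{Ll}. If $a$ is a standard Cauchy variable
and $f$ is bounded and holomorphic in the lower half-plane, then $\E f(a)=f(-i)$. On a single Green
function, therefore, a Cauchy potential acts as absorption, and absorption gives exponential decay.
Two things prevent us from applying this to \eqref{eq:RA}.

First, the two factors are holomorphic in opposite half-planes of the potential. To separate them
we show that $H=m^{1/2}Tm^{1/2}+v$, where $T$ is bounded, and $m>0$ and $v$ are diagonal with
entries that are independent given $T$. Then
\[
H-E_j=m^{1/2}\Big(T+\frac{v-E_j}{m}\Big)m^{1/2}~.
\]
If $E_1\ne E_2$, the two potentials $(v-E_j)/m$ have a joint density, and they can be moved into
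the complex plane independently.

Second, this density is not of Cauchy type; it even vanishes on a half-plane. Moving the contour
therefore creates a complex weight, whose total variation is exponentially large in the volume. We
replace this weight by a \emph{probability} measure with absorption $\eta$, at the price of an
error which is effectively smaller than a high power of $\eta$. The absorption is supplied by the
rare sites at which $m$ is small. The error lives on potentials so large that the site is almost
removed from the lattice, and it becomes small after averaging over the neighbouring sites. An
expansion in the errors then converges. The general idea of representing a complex weight by a
positive one on the complexified space comes from the literature on the sign problem
\cite{Sa,Wei}.

Our constants depend on the band width and deteriorate as $\omega\to0$, so we obtain neither
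semicircle asymptotics nor the spectral type. We need the range to be finite and the hopping to be
random. This leaves out the profile $J=(-W^2\Delta+1)^{-1}$ of \cite{DPS}, and the Anderson model
with purely diagonal disorder.

Section~\ref{s:result} states a bound which is uniform in the volume and derives
Theorem~\ref{thm:main} from it. Section~\ref{s:prelim} contains the factorisation and some facts
about measures on a product of half-planes. The bound is proved in Section~\ref{s:proof}, and
Section~\ref{s:appl} gives the applications. Supersymmetry is not used in the proofs.

\section{Main result}\label{s:result}

\subsection{Statement of the main technical result}

Let $H=(H_{xy})_{x,y\in\Z^d}$ be a Hermitian matrix whose entries are Gaussian and independent up
to symmetry, with mean $h_{xy}$ and variance $J_{xy}=\E|H_{xy}-h_{xy}|^2$. Either all the entries
are real ($\beta=1$), or the off-diagonal variables $H_{xy}-h_{xy}$ have rotation-invariant complex
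laws ($\beta=2$). We assume that for some $W,K\ge1$:
\begin{enumerate}[H1)]
\item $J_{xy}=0$ for $|x-y|>W$;
\item $J_{xy}\le K$ and $J_{xx}\ge1/K$;
\item $|h_{xy}|\le K\sqrt{J_{xy}}$. [Thus every non-zero entry is random.]
\end{enumerate}
This class contains the usual band operators, Wegner's orbital models, and any bounded operator of
finite range perturbed by weak Gaussian noise within its range.

For $\Lambda\subset\Z^d$, let $H_\Lambda$ be the restriction of $H$ to $\Lambda$, and let
$G^\Lambda(z)=(H_\Lambda-z)^{-1}$. For infinite $\Lambda$, the operator $H_\Lambda$ is almost surely
essentially self-adjoint on finitely supported functions. Indeed, the entries grow at most
logarithmically, so the commutator of $H_\Lambda$ with $(1-|x|/R)_+$ tends to zero in norm as
$R\to\infty$, and this excludes $\ell^2$ solutions of $H_\Lambda\psi=\pm i\psi$. In particular,
$G^\Lambda$ is the strong limit of its finite-volume versions.

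An \emph{observable} of degree $n$ is a product $F$ of $n$ factors, each of the form
\[
G_{xy}(z_1)~,\qquad G_{xy}(z_2)~,\qquad\text{or}\qquad H_{xy}\quad(x\ne y)~,
\]
where the indices vary from factor to factor. Its support $X_F$ is the set of all the indices, and
$\len F$ is the largest value of $|x-y|$ among the factors. For $\Lambda\supset X_F$, we write
$F_\Lambda$ for the value of $F$ at $G=G^\Lambda$, and $\langle F\rangle_\Lambda=\E F_\Lambda$.

Fix two real energies $E_1\ne E_2$ and two signs $\eps_1,\eps_2\in\{\pm1\}$. Let $E=(E_1,E_2)$ and
\[
\C^2_\eps=\{z:\ \eps_j\Im z_j>0,\ j=1,2\}~,\qquad U_r=\{z:\ |z_j-E_j|<r,\ j=1,2\}~.
\]
The function $\langle F\rangle_\Lambda$ is holomorphic in $\C^2_\eps$. Throughout, $c,C>0$ depend
only on $d,W,K,E_1,E_2$, and any further dependence is shown by a subscript.

\begin{mainprop}
Assume H1)--H3). There exists $r>0$, depending only on $d,W,K,E_1,E_2$, such that for every
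observable $F$ of degree $n$ and every finite $\Lambda\supset X_F$ the function
$\langle F\rangle_\Lambda$ extends holomorphically to $\C^2_\eps\cup U_r$, and
\[
|\langle F\rangle_\Lambda|\le C_n\qquad\text{in }U_r~.
\]
\end{mainprop}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Assume H1)--H3), and let $E_1\neq E_2$. Let $F,F'$ be observables of degree at most $n$ supported in
$\Lambda$, and let $\Lambda\subset\Lambda'\subset\Z^d$ be finite or infinite. Then
$\langle F\rangle_\Lambda$ extends holomorphically from $\C^2_\eps$ to $U_{r/2}$, and in $U_{r/2}$
\begin{align}
|\langle F\rangle_\Lambda|&\le C_n\,e^{-c\len F}~,\label{eq:decay}\\
|\langle F\rangle_{\Lambda'}-\langle F\rangle_\Lambda|
&\le C_n\,e^{-c\dist(X_F,\Lambda'\setminus\Lambda)}~,\label{eq:volume}\\
|\langle FF'\rangle_\Lambda-\langle F\rangle_\Lambda\langle F'\rangle_\Lambda|
&\le C_n\,e^{-c\dist(X_F,X_{F'})}~.\label{eq:cluster}
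\end{align}
\end{thm}

In particular, \eqref{eq:RA} exists, is real analytic on $\{E_1\ne E_2\}$, and decays exponentially
in $|x-y|$. The special case $F=G_{xx}(z_1)$ shows that the averaged density of states is real
analytic on $\R$.

\begin{rmk}
The condition $E_1\ne E_2$ cannot be dropped. By the resolvent identity,
$\sum_y\E|G_{xy}(E_1+it)|^2=t^{-1}\,\E\Im G_{xx}(E_1+it)$, and this diverges as $t\downarrow0$
wherever the density of states is positive.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat finite sets; infinite ones follow by exhaustion, using \eqref{eq:volume}.

First suppose that $\eps_j\Im z_j\ge Y$ for $j=1,2$, where $Y\geq 1$ is a large constant. Iterating
the identity $G^\Lambda_{xy}=-G^\Lambda_{xx}\sum_{x'\ne x}H_{xx'}G^{\Lambda\setminus\{x\}}_{x'y}$,
valid for $x\ne y$, we bound $|G^\Lambda_{xy}|$ by a sum over self-avoiding paths from $x$ to $y$.
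A path with $l$ edges contributes $Y^{-l-1}$ times the product of the moduli of the entries on these
edges. Those entries are independent, so for large $Y$
\[
\sum_{y:\,|y-x|\ge R}\E|G^\Lambda_{xy}|\le e^{-R}~,\qquad R\ge0~.
\]
The identity $G^{\Lambda'}_{xy}-G^\Lambda_{xy}
=-\sum_{u\in\Lambda,\,u'\in\Lambda'\setminus\Lambda}G^\Lambda_{xu}H_{uu'}G^{\Lambda'}_{u'y}$ then
gives $\E|G^{\Lambda'}_{xy}-G^\Lambda_{xy}|\le Ce^{-\dist(x,\Lambda'\setminus\Lambda)}$. All the
Green functions are bounded by $1$, and the entries of $H$ have all moments. Hence H\"older's
inequality yields
\[
\E|F_\Lambda|^2\le C_ne^{-c\len F}~,\qquad
\E|F_{\Lambda'}-F_\Lambda|^2\le C_ne^{-c\dist(X_F,\Lambda'\setminus\Lambda)}~,
\]
and \eqref{eq:decay} and \eqref{eq:volume} follow. For \eqref{eq:cluster} we may assume that the
supports are disjoint. Use the last bound to replace $\Lambda$, in each of $F$ and $F'$, by its part
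within distance $\dist(X_F,X_{F'})/3$ of the respective support. The two resulting variables are
independent.

Now let $\mathcal O=U_r\cup\{\eps_j\Im z_j>r/2,\ j=1,2\}$. This set is open and connected. By the
Main Proposition, the three functions to be estimated are holomorphic and bounded by $C_n$ in
$\mathcal O$. Fix a ball $\mathcal B\subset\mathcal O$ in the region just treated. Hadamard's
three-circle theorem, applied along chains of balls, gives $c>0$ such that
\[
\sup_{U_{r/2}}|u|\le\big(\sup_{\mathcal B}|u|\big)^c
\]
for every holomorphic $u$ on $\mathcal O$ with $|u|\le1$. This carries the three bounds from
$\mathcal B$ to $U_{r/2}$.
\end{proof}

\section{Preliminaries: two potentials at each site}\label{s:prelim}

In this section and the next, $\Lambda$ is finite and $H=H_\Lambda$. We write $x\sim y$ if
$0<|x-y|\le W$. Neighbours and connectedness refer to this relation, and $D$ is the number of
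neighbours of a site of $\Z^d$. For $S\subset\Lambda$, let $\bar S$ consist of $S$ and its
neighbours in $\Lambda$. We fix the integers
\begin{equation}\label{eq:kN}
k=2D+8~,\qquad N=40\,d\,(k+7)(D^2+1)~.
\end{equation}

\subsection{Factorisation of the entries}

\begin{lemma}\label{l:factor}
One can realise $H$ on a probability space with a $\sigma$-algebra $\F$ so that
\[
H_{xx}=v_x~,\qquad H_{xy}=\sqrt{m_xm_y}\;T_{xy}\quad(x\ne y)~,
\]
and the following holds. The matrix $T$ is Hermitian and $\F$-measurable, $\|T\|\le C$, and
$T_{xy}=0$ unless $x\sim y$. Given $\F$, the pairs $(v_x,m_x)\in\R\times(0,\infty)$ are independent,
with densities
\begin{equation}\label{eq:phi}
\varphi_x(v,m)=\frac{m^k}{Z_x}
\exp\Big\{-\frac{(v-h_{xx})^2}{2J_{xx}}-m^2-b_xm+g_x\sqrt m\Big\}~.
\end{equation}
Here $0\le b_x\le C$, and $\E\exp\{p\sum_{x\in S}|g_x|^{4/3}\}\le C_p^{|S|}$ for all $p>0$ and
$S\subset\Lambda$.
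\end{lemma}

\begin{proof}
Orient each edge $e=\{x,y\}$ with $J_{xy}>0$, and write $H_{xy}=2\sqrt{J_{xy}/\beta}\;\vartheta t$
with $|\vartheta|=1$ and $t>0$. Given $\vartheta$, the density of $t$ is proportional to
$t^{\beta-1}e^{-2t^2+\tau t}$, where $\tau=\tau(\vartheta)$ is real and $|\tau|\le3K$ by H3). We use
the classical integral
\[
\int_0^\infty u\,e^{-u^4-t^4/u^4}\,du=\frac{\sqrt\pi}{4}\,e^{-2t^2}~,
\]
which is a form of Legendre's duplication formula. It shows that we may take $t=ss'$, where the
positive variables $s,s'$ have joint density proportional to
$s^{\beta-1}s'^{\,\beta+1}e^{-s^4-s'^4+\tau ss'}$. To remove the coupling, as in the
Hubbard--Stratonovich transformation, let $g_e$ be the sum of $s+\tau s'$ and an independent standard
Gaussian variable. Given $\vartheta$ and $g_e$, the density of $(s,s')$ is proportional to
\[
s^{\beta-1}e^{-s^4-s^2/2+g_es}\;\cdot\;s'^{\,\beta+1}e^{-s'^4-\tau^2s'^2/2+\tau g_es'}~,
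\]
so $s$ and $s'$ are conditionally independent. Assign $s$ to $x$ and $s'$ to $y$, and do this
independently for all the edges.

Each site $x$ now owns variables $s_1,\dots,s_l$, with $l\le D$. Their conditional densities are
proportional to $s^{k_i-1}\exp\{-s^4-\tau_i^2s^2/2+\tau_ig_{e_i}s\}$, where $k_i\le4$ and
$|\tau_i|\le3K$. Give $x$ one more independent variable $s_0$, with density proportional to
$s^{k_0-1}e^{-s^4}$, where $k_0>0$ is chosen so that $\sum_{i=0}^lk_i=2k+2$. Put
\[
m_x=\Big(\sum_{i=0}^ls_i^4\Big)^{1/2}~,\qquad \hat s_i=s_i/\sqrt{m_x}\in(0,1]~,
\]
and let $\F$ be generated by all the variables $\vartheta$, $g_e$ and $\hat s_i$. Then
$T_{xy}=2\sqrt{J_{xy}/\beta}\;\vartheta\hat s\hat s'$ is bounded. Passing to the polar coordinates
$(\sqrt{m_x},\hat s)$ at each site gives the conditional independence and \eqref{eq:phi}, with
$b_x=\sum_{i\geq 1}\tau_i^2\hat s_i^2/2$ and $g_x=\sum_{i\geq1}\tau_i\hat s_ig_{e_i}$. The last
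assertion holds because the $g_e$ are independent and have uniformly sub-Gaussian tails.
\end{proof}

Let $M_x=\exp\{C_0(1+|g_x|^{4/3})\}$, with a large constant $C_0$, and $M_S=\prod_{x\in S}M_x$. Then
\begin{equation}\label{eq:moments}
\E M_S^p\le C_p^{|S|}~.
\end{equation}
Young's inequality $|g|\sqrt m\le m^2/10+C|g|^{4/3}$ gives
\begin{align}
\varphi_x(v,m)&\ge M_x^{-1}m^ke^{-C(v^2+m^2)}~,\label{eq:lower}\\
|\partial_v^l(m\partial_m)^{l'}\varphi_x(v,m)|&\le C_{l,l'}M_x\,m^ke^{-c(v^2+m^2)}~,\label{eq:deriv}\\
|\varphi_x(\alpha v+\alpha_0,\alpha m)|&\le CM_x\,m^ke^{-c(v^2+m^2)}~.\label{eq:complex}
\end{align}
In the last line $\alpha,\alpha_0\in\C$, $|\alpha-1|\le1/10$, and $\alpha_0$ is bounded.

\subsection{Deformation of the contour}

Let $\HH=\{\Im a<0\}$ and $\one=(1,1)$. The \emph{depth} of a point $a\in\overline\HH{}^2$ is
$\min(-\Im a_1,-\Im a_2)$. Let $\mathcal A$ be the space of bounded continuous functions on
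$\overline\HH{}^2$ which are holomorphic in $\HH^2$. Two complex measures on $\overline\HH{}^2$ are
\emph{equivalent}, $\lambda\simeq\lambda'$, if they give the same integral to every
$f\in\mathcal A$. If both are carried by the open set $\HH^2$, the same is then true of every bounded
holomorphic $f$ on $\HH^2$, as one sees by approximating $f$ by $f(\cdot-it\one)$. We identify
densities on $\R^2$ with measures, and write $\|\lambda\|$ for the total variation. In a relation
between measures, $O(t)$ stands for a measure carried by $\HH^2$ with total variation at most $Ct$.

Put $\gamma=\min(1,|E_1-E_2|/100)$ and $\zeta_j=E_j+i\eps_j\gamma$. Every $z\in U_{2\gamma}$ can be
written uniquely as $z=\alpha\zeta+\alpha_0\one$, and then $|\alpha-1|<1/10$ and $|\alpha_0|\le C$.
Define
\[
\varphi_{x,z}(v,m)=\alpha^2\varphi_x(\alpha v+\alpha_0,\alpha m)~.
\]
If $F$ contains $n_1$ entries of $H$ and $n_2$ Green functions, then for
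$z\in U_{2\gamma}\cap\C^2_\eps$
\begin{equation}\label{eq:cont}
\E[F_\Lambda(z)\mid\F]=\alpha^{n_1-n_2}\int F_\Lambda(\zeta)
\prod_{x\in\Lambda}\varphi_{x,z}(v_x,m_x)\,dv_x\,dm_x~.
\end{equation}
Indeed, for real $\alpha,\alpha_0$ this is the change of variables $H\to\alpha H+\alpha_0$. Both
sides are holomorphic in the convex set $U_{2\gamma}\cap\C^2_\eps$, which contains $\zeta$, so the
identity holds throughout it. By \eqref{eq:moments} and \eqref{eq:complex}, the expectation of the
right-hand side continues $\langle F\rangle_\Lambda$ to $U_{2\gamma}$. Taking absolute values gives
only the bound $C_nC^{|\Lambda|}$, and our task is to remove the factor $C^{|\Lambda|}$.

Consider the pair of potentials
\[
a^z(v,m)=\Big(\eps_1\frac{v-z_1}{m},\ \eps_2\frac{v-z_2}{m}\Big)~.
\]
Let $\mu_{x,z}$ be the image of $\varphi_{x,z}$ under $a^\zeta$. It is carried by $\HH^2$, since
$a^\zeta(v,m)$ has depth $\gamma/m$. Let $\rho_x$ be the image of $\varphi_x$ under $a^E$, which is a
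probability measure on $\R^2$. The argument used for \eqref{eq:cont} shows that
$\int f\,d\mu_{x,z}=\int f(a^z)\varphi_x\,dv\,dm$ for $f\in\mathcal A$ and
$z\in U_{2\gamma}\cap\C^2_\eps$. Taking $f=1$ and continuing in $z$, or letting $z\to E$, we get
\begin{equation}\label{eq:murho}
\mu_{x,z}(\HH^2)=1\quad(z\in U_{2\gamma})~,\qquad \mu_{x,E}\simeq\rho_x~.
\end{equation}

Since $E_1\ne E_2$, the map $a^E$ is an invertible linear function of $(v/m,1/m)$. Its range is a
half-plane
\[
\Pi=\{a\in\R^2:\ e_1a_1+e_2a_2>0\}~,\qquad e_1,e_2\in\{\pm1\}~,
\]
on which $\rho_x$ has the density $|E_1-E_2|^{-1}m^3\varphi_x(v,m)$. The derivatives
$\partial/\partial a_j$ are linear combinations of $m\partial_v$ and
$m(v\partial_v+m\partial_m)$, and the boundary of $\Pi$ corresponds to $m=\infty$. By
\eqref{eq:deriv}, $\rho_x$ is therefore smooth on $\R^2$. As $|a|\le C(1+|v|)/m$ and $k\ge8$, we also
have
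\begin{equation}\label{eq:rho}
\int(1+|a|)^8\,|\nabla^l\rho_x(a)|\,da\le C_lM_x~,\qquad l\ge0~.
\end{equation}

\subsection{Equivalent measures}

Let $S_t\lambda$ be the translate of $\lambda$ by $-it\one$, and put
\[
\partial=\frac{\partial}{\partial a_1}+\frac{\partial}{\partial a_2}~,\qquad
\kappa(a)=\frac1{\pi^2(1+a_1^2)(1+a_2^2)}~,\qquad \lambda_L(a)=L^{-2}\lambda(a/L)~.
\]
Both $\lambda\mapsto S_t\lambda$, for $t\ge0$, and $\lambda\mapsto\lambda_L$ preserve equivalence.

\begin{lemma}\label{l:equiv}\hfill
\begin{enumerate}
\item If $\lambda$ is a smooth density on $\R^2$, integrable together with its derivatives, then for
$t>0$
\[
\lambda\simeq S_t\sum_{l=0}^{N-1}\frac{(-it\partial)^l}{l!}\lambda
+O\big(t^N\|\partial^N\lambda\|\big)~.
\]
\item Let $\xi$ be a smooth complex density with $\int\xi=0$ and
$\int(1+|a|)^8|\nabla^l\xi|\le M$ for $l\le4$. Then $\xi\simeq\tilde\xi$ for a \emph{real} density
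$\tilde\xi$ with $|\tilde\xi|\le CM\kappa$.
\item There are real densities $q,\nu,\theta$ on $\R^2$ with $q\simeq\nu+\theta$ and the following
properties. The function $q$ is a probability density with $q\ge c\kappa$, and
$\nu\in C_c^\infty(\Pi)$. The function $\theta$ is smooth, is integrable together with its
derivatives, is supported in $\{|a_1|\ge1,\ |a_2|\ge1\}$, and satisfies
\begin{equation}\label{eq:vanish}
\int a_1^{-l_1}a_2^{-l_2}\,\theta(a)\,da=0\qquad(l_1,l_2\ge0,\ \ l_1+l_2<N)~.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, let $f\in\mathcal A$ and $u(t)=\int f(a-it\one)\lambda(a)\,da$. The function $u$
is continuous for $t\ge0$. For $t>0$, integration by parts gives
$u^{(l)}(t)=\int f(a-it\one)\,(i\partial)^l\lambda(a)\,da$. Now apply Taylor's formula
\[
u(0)=\sum_{l<N}\frac{(-t)^l}{l!}u^{(l)}(t)+\frac{(-1)^N}{(N-1)!}\int_0^ts^{N-1}u^{(N)}(s)\,ds~.
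\]

For the second item, let $\chi_j=(a_j+i)/(a_j-i)$. The map $\chi=(\chi_1,\chi_2)$ takes $\HH^2$ to
the bidisc, and $\kappa$ to the uniform measure on the torus. For $l\in\Z^2_{\ge0}$ put
$\xi_l=\int\chi^l\xi$, so that $\xi_0=0$. Since
$(1+a_j^2)\,\partial\chi^l/\partial a_j=-2il_j\chi^l$, two integrations by parts in each variable
give $|\xi_l|\le CM(1+l_1)^{-2}(1+l_2)^{-2}$. Hence
\[
\tilde\xi=2\kappa\,\Re\sum_l\xi_l\,\overline{\chi^l}
\]
obeys the required bound, and $\int\chi^l\tilde\xi=\xi_l$ for all $l\in\Z^2_{\geq0}$. View
$f\in\mathcal A$ as a function of $\chi$. For $t<1$ the Taylor series of $f(t\chi)$ converges
absolutely on the torus, so this function has the same integral against $\xi$ and $\tilde\xi$. Let
$t\uparrow1$ and use dominated convergence.

For the third item, let $\psi$ be a smooth probability density supported in the square
$\mathcal Q=\{4\le e_ja_j\le6,\ j=1,2\}\subset\Pi$, and put $q=\psi*\kappa$. Clearly $q\ge c\kappa$.
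The map $s\mapsto(s,-1/s)$ sends $\HH$ into $\HH^2$ and $-i$ to $-i\one$. So for $f\in\mathcal A$ and
$b\in\R^2$ the Poisson formula gives
\[
\int f(b+a)\kappa(a)\,da=f(b-i\one)=\int f\big(b+(s,-1/s)\big)\frac{ds}{\pi(1+s^2)}~.
\]
Thus $q\simeq\lambda$, where $\lambda$ is the convolution of $\psi$ with the law of $(s,-1/s)$ for a
Cauchy variable $s$. The density $\lambda$ is smooth and has integrable derivatives.

One of the numbers $|s|$, $1/|s|$ is at most $1$. Hence at every point of the support of $\lambda$
one of the coordinates satisfies $3\le e_ja_j\le7$. The part of this support on which
$\min(|a_1|,|a_2|)\le1$ is therefore a compact subset of $\Pi$. Choose a real
$\phi\in C_c^\infty(\Pi)$ equal to $1$ on it. Then $(1-\phi)\lambda$ is supported in
$\{|a_1|,|a_2|\ge1\}$. The functions $a_1^{-l_1}a_2^{-l_2}$ are linearly independent on $\mathcal Q$,
so there is a real smooth $\nu_0$, supported in $\mathcal Q$, for which
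$\theta=(1-\phi)\lambda-\nu_0$ satisfies \eqref{eq:vanish}. Take $\nu=\phi\lambda+\nu_0$.
\end{proof}

From now on $q,\nu,\theta$ are fixed. Note that $\int\theta=0$, and hence $\int\nu=1$.

\section{Proof of the Main Proposition}\label{s:proof}

We shall use the following bound several times. If $\mathsf A$ is a matrix with
$\Im\mathsf A=(\mathsf A-\mathsf A^*)/2i\le-\Gamma$, where $\Gamma$ is diagonal and positive definite,
then
\begin{equation}\label{eq:diss}
\|\Gamma^{1/2}\mathsf A^{-1}\Gamma^{1/2}\|\le1~.
\end{equation}
This holds because $\Im(\Gamma^{-1/2}\mathsf A\Gamma^{-1/2})\le-1$.

Let $L$ be a large number, to be chosen at the end; the constants $c,C$ do not depend on it. Put
\begin{equation}\label{eq:scales}
\eta=L^{-k-7}~,\qquad\delta=\gamma L^{-1/2}~,\qquad r=L^{-N}~,
\end{equation}
and let $z\in U_r$. We condition on $\F$, and call a site $x$ \emph{good} if $M_x\le L$. The proof
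rests on three lemmata. The first one produces the positive measure.

\begin{lemma}\label{l:site}
If $L$ is large enough, then for every $x$ there is a probability measure $P_x$, carried by points of
depth at least $\eta$, with the following properties. The measure $Q_x=\mu_{x,z}-P_x$ has total mass
zero, and $\|Q_x\|\le CM_x$. If $x$ is good, then
\begin{equation}\label{eq:Q}
Q_x\simeq-L^{-k-3}S_\eta\theta_L+O(L^{1-N})~,
\end{equation}
and each of $P_x$, $Q_x$ is equivalent to a measure of the form
\begin{equation}\label{eq:deep}
\lambda+O(L^{1-N})~,\qquad\|\lambda\|\le CL~,\quad
\lambda\text{ carried by points of depth at least }\delta~.
\end{equation}
\end{lemma}

Write $X=X_F$, so that $|X|\le2n$. In the integral \eqref{eq:cont}, freeze the variables $(v_x,m_x)$
with $x\in X$. This freezes the factors $H_{xy}$ of $F$. Let $a_x=a^\zeta(v_x,m_x)$ for
$x\in\Lambda$. The other factors are
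\begin{equation}\label{eq:G}
G_{xy}(\zeta_j)=\frac{\eps_j}{\sqrt{m_xm_y}}\,(\mathsf A_j^{-1})_{xy}~,\qquad
\mathsf A_j=\eps_jT+\operatorname{diag}(a_{u,j})_{u\in\Lambda}~,\qquad x,y\in X~.
\end{equation}
We regard their product as a function $f$ of the variables $a_x\in\HH^2$, $x\in\Lambda\setminus X$.
It is holomorphic. Since $\Im a_{x,j}=-\gamma/m_x$ on $X$, the bound \eqref{eq:diss} gives
$|f|\le\gamma^{-n}$. Expanding $\mu_{x,z}=P_x+Q_x$, we obtain
\begin{equation}\label{eq:expansion}
\int f\prod_{x\notin X}d\mu_{x,z}=\sum_{A\subset\Lambda\setminus X}I_A~,\qquad
I_A=\int f\prod_{x\in A}dQ_x\prod_{x\notin A\cup X}dP_x~.
\end{equation}
The next two lemmata say that $I_A$ is small if $A$ is large, and also if $A$ is spread out. Let
$\ell(A)$ be the least cardinality of a subset of $\Z^d$ which contains $A\cup X$ and all of whose
connected components meet $X$.

\begin{lemma}\label{l:small}
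For large $L$, \ $|I_A|\le C_{n,L}\,M_{\bar A}^N\,\big(CL^{-N/(4(D^2+1))}\big)^{|A|}$.
\end{lemma}

\begin{lemma}\label{l:tree}
For large $L$, \ $|I_A|\le C_{n,L}\,M_A\,C^{|A|}\exp\{-c\eta^4\ell(A)\}$.
\end{lemma}

\begin{proof}[Proof of Main Proposition]
By \eqref{eq:kN} and \eqref{eq:scales}, $L^{-N/(8(D^2+1))}=\eta^{5d}$. The geometric mean of the two
bounds therefore gives
\[
|I_A|\le C_{n,L}\,M_{\bar A}^N\,(C\eta^{5d})^{|A|}\,e^{-c\eta^4\ell(A)}~.
\]
Integrate over the frozen variables. By \eqref{eq:complex} and $|H_{xy}|\le C\sqrt{m_xm_y}$, this
contributes a factor of at most $C_nM_X$. Then take the expectation and use \eqref{eq:moments}:
\begin{equation}\label{eq:sum}
|\langle F\rangle_\Lambda|\le C_{n,L}\sum_A(C\eta^{5d})^{|A|}\,e^{-c\eta^4\ell(A)}~.
\end{equation}

For each $A$ choose a set which attains $\ell(A)$. In each of its components choose a root in $X$,
walk from the root around a spanning tree, and list the points of $A$ in the order of their first
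visits. This attaches to each $x\in X$ a sequence $x=y_0,y_1,\dots,y_l$, possibly with $l=0$. The
points $y_i$ with $i\geq1$ enumerate $A$, and the sum of all the distances $|y_i-y_{i-1}|$ is at most
$2W\ell(A)$. Hence the sum in \eqref{eq:sum} is at most
\[
\Bigg[\sum_{l\ge0}\Big(C\eta^{5d}\sum_{y\in\Z^d}e^{-c\eta^4|y|/(2W)}\Big)^l\Bigg]^{|X|}
\le\Big[\sum_{l\ge0}(C'\eta^d)^l\Big]^{2n}~.
\]
Fix $L$, independently of $n$ and $\Lambda$, so large that the lemmata apply and $C'\eta^d\le1/2$.
Then $|\langle F\rangle_\Lambda|\le C_n$ in $U_r$.
\end{proof}

It remains to prove the three lemmata.

\begin{proof}[Proof of Lemma~\ref{l:site}]
For any probability measure $P_x$, the statements about the mass and the norm of $Q_x$ follow from
\eqref{eq:murho} and \eqref{eq:complex}. If $x$ is not good, we take for $P_x$ the point mass at
$-i\one$.

Let $x$ be good, and write $\rho=\rho_x$. By \eqref{eq:complex} and Cauchy's estimate in the variable
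$z$,
\[
\|\mu_{x,z}-\mu_{x,E}\|\le CM_xr\le CL^{1-N}~.
\]
Together with \eqref{eq:murho}, \eqref{eq:rho} and item 1 of Lemma~\ref{l:equiv}, this gives
\[
\mu_{x,z}\simeq S_\eta(\rho+\eta\xi)+O(L^{1-N})~,\qquad
\xi=\sum_{l=1}^{N-1}\frac{\eta^{l-1}(-i\partial)^l}{l!}\rho~.
\]
We have $\int\xi=0$. By \eqref{eq:rho} and item 2, we may replace $\xi$ by a real density
$\tilde\xi$ with $\int\tilde\xi=0$ and $|\tilde\xi|\le CL\kappa$. The density $\rho+\eta\tilde\xi$
is real, but it need not be positive, since $\rho$ vanishes outside $\Pi$. We correct it with the
help of item 3, and define
\begin{equation}\label{eq:P}
P_x=S_\eta\Big[\big(\rho-L^{-k-3}\nu_L\big)+\big(L^{-k-3}q_L+\eta\tilde\xi\big)\Big]~.
\end{equation}

This measure has mass one. We check that both summands in \eqref{eq:P} are non-negative for large
$L$. On the support of $\nu_L$, the point $L^{-1}(v/m,1/m)$ lies in a fixed compact subset of
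$\R\times(0,\infty)$. Thus $|v|\le C$ and $c/L\le m\le C/L$ there, and \eqref{eq:lower} gives
\[
\rho\ge cM_x^{-1}L^{-k-3}\ge cL^{-k-4}~,\qquad\text{whereas}\qquad L^{-k-3}|\nu_L|\le CL^{-k-5}~.
\]
Next, $q_L\ge c\kappa_L\ge cL^{-2}\kappa$, so
\[
L^{-k-3}q_L\ge cL^{-k-5}\kappa~,\qquad\text{whereas}\qquad\eta|\tilde\xi|\le CL^{-k-6}\kappa~.
\]
Hence $P_x$ is a probability measure. Since $\nu_L-q_L\simeq-\theta_L$, we obtain \eqref{eq:Q}.

The measure $\mu_{x,z}$ has the form \eqref{eq:deep}. Indeed, its part with $m\le L^{1/2}$ has depth
at least $\delta$, and the remainder has norm at most $CLe^{-cL}$ by \eqref{eq:complex}. Also
$\|\partial^l\theta_L\|\le C_lL^{-l}$, so item 1 with $t=1$ shows that $S_\eta\theta_L$ is equivalent
to a measure of this form. By \eqref{eq:Q}, so are $Q_x$ and $P_x=\mu_{x,z}-Q_x$.
\end{proof}

The first term of \eqref{eq:Q} is larger than $\eta$ in total variation. It becomes small only
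through the cancellations \eqref{eq:vanish}, which we exploit next.

\begin{proof}[Proof of Lemma~\ref{l:small}]
At most $D^2+1$ sites can be reached from a given one in two steps or fewer. We can therefore choose
a non-random set $A'\subset A\setminus\bar X$ such that the neighbourhoods $\overline{\{x\}}$,
$x\in A'$, are pairwise disjoint and
\begin{equation}\label{eq:Aprime}
|A'|\ge\frac{|A|-(D+1)|X|}{D^2+1}~.
\end{equation}
These neighbourhoods do not meet $X$. Let $A''$ be the set of $x\in A'$ for which all the sites of
$\overline{\{x\}}$ are good.

The function $f$ is bounded and holomorphic in each variable. So, by Fubini's theorem, any of the
measures in $I_A$ may be replaced by an equivalent measure carried by $\HH^2$. For $x\in A''$ we use
\eqref{eq:Q} at $x$ and \eqref{eq:deep} at the neighbours of $x$. The product measure on
$\overline{\{x\}}$ becomes the sum of a main part
\begin{equation}\label{eq:mainpart}
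-L^{-k-3}\,S_\eta\theta_L\otimes\bigotimes_{y\sim x}\lambda_y
\end{equation}
and a remainder of norm at most $CL^{D+1-N}$. Expand the product over $x\in A''$, and consider the
term in which the main part is taken exactly at the sites of a set $B\subset A''$.

In this term fix all the variables except $a_x$, $x\in B$. The neighbours of $B$ then have depth at
least $\delta$. Write $a_{x,j}=w_{x,j}^{-1}-i\eta$ for $x\in B$. On the support of $S_\eta\theta_L$
the numbers $w_{x,j}$ are real, and $|w_{x,j}|\le1/L$. No two sites of $B$ are neighbours, so the
restriction of $\mathsf A_j^{-1}$ to $\Lambda\setminus B$ is the inverse of the Schur complement
\[
\mathsf A_j\big|_{\Lambda\setminus B}-\sum_{x\in B}\frac{w_{x,j}}{1-i\eta w_{x,j}}\;t_xt_x^*~,
\]
where $t_x$ is the column of $T$ with index $x$. The vectors $t_x$ have bounded norms and disjoint
supports, which consist of neighbours of $B$. For all complex $w$ with $|w_{x,j}|\le c\delta$, the
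sum therefore has norm at most $\delta/2$, and it acts only on sites outside $X$ whose depth is at
least $\delta$. So \eqref{eq:diss} still applies, with $\Gamma_{xx}=\gamma/m_x$ on $X$. It follows
that $f$ extends holomorphically to this polydisc in the variables $w$, and is bounded there by
$\gamma^{-n}$.

Expand $f$ in a Taylor series in $w$. A coefficient of total order $l$ is bounded by
$\gamma^{-n}(c\delta)^{-l}$. The integral of $w_{x,1}^{l_1}w_{x,2}^{l_2}$ against $S_\eta\theta_L$ is
bounded by $\|\theta\|L^{-l_1-l_2}$, and by \eqref{eq:vanish} it is zero if $l_1+l_2<N$. Since
$\delta L=\gamma L^{1/2}$, we get
\[
\Big|\int f\prod_{x\in B}d(S_\eta\theta_L)(a_x)\Big|
\le\gamma^{-n}\Big(\|\theta\|\sum_{l\ge N}(l+1)(c\delta L)^{-l}\Big)^{|B|}
\le\gamma^{-n}\big(CL^{-N/2}\big)^{|B|}~.
\]

Now bound the integrals over the other variables by total variations. The measures $\lambda_y$ in
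\eqref{eq:mainpart} contribute at most $CL^D$ for each $x\in B$. Each untouched $Q_x$ contributes at
most $CM_x$, and each untouched $P_x$ contributes $1$. Summing over $B$ and using $N\ge4(D+1)$, we
obtain
\[
|I_A|\le\gamma^{-n}\,C^{|A|}M_A\,L^{-N|A''|/4}~.
\]
For $x\in A'\setminus A''$ we have $M_{\overline{\{x\}}}>L$. Hence
$L^{-N|A''|/4}\le M_{\bar A}^{N/4}L^{-N|A'|/4}$, and \eqref{eq:Aprime} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:tree}]
This time we keep the measures $P_x$ and $Q_x$ as they are, and use a random walk expansion. Let
$S=\overline{A\cup X}$ and $O=\Lambda\setminus S$. Every site outside $A\cup X$ has depth at least
$\eta$. This applies to the sites of $O$ and to all their neighbours.

Consider one factor \eqref{eq:G}, and drop the index $j$. The matrix $R=(\mathsf A_{SS})^{-1}$ is
block diagonal with respect to the components of $S$, and $\Im R\ge0$. By the Schur formula,
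\begin{gather*}
(\mathsf A^{-1})_{SS}=R+R\,T_{SO}\,\big(\mathsf B+a_O+i\eta\big)^{-1}\,T_{OS}\,R~,\\
\mathsf B=\eps T_{OO}-i\eta-T_{OS}RT_{SO}~,
\end{gather*}
where $a_O=\operatorname{diag}(a_u)_{u\in O}$. Clearly $\Im\mathsf B\le-\eta$, and \eqref{eq:diss}
gives $\|\mathsf B\|\le C_1/\eta$ for some $C_1\ge1$. With $t=C_1^2\eta^{-3}$ we therefore have
\[
\|\mathsf B+it\|^2\le t^2-2t\eta+\|\mathsf B\|^2\le t^2\big(1-\eta^4/C_1^2\big)~.
\]
The diagonal matrix $\mathsf Z=(a_O+i\eta-it)^{-1}$ has norm at most $1/t$. Hence
\[
(\mathsf B+a_O+i\eta)^{-1}=\sum_{l\ge1}\mathsf Z\,\big(-(\mathsf B+it)\,\mathsf Z\big)^{l-1}~.
\]
This gives an expansion $G_{xy}=\sum_{l\ge0}G^{(l)}_{xy}$, in which the term $l=0$ comes from $R$.
By \eqref{eq:diss}, $|G^{(0)}_{xy}|\le1/\gamma$. Also by \eqref{eq:diss}, for $x\in X$ the row of
$RT_{SO}$ and the column of $T_{OS}R$ with index $x$ have norms at most $C\sqrt{m_x/\eta}$. Thus
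\begin{equation}\label{eq:Gl}
|G^{(l)}_{xy}|\le Ce^{-2c\eta^4l}~,\qquad l\ge0~.
\end{equation}

Write out the matrix products in $G^{(l)}_{xy}$, splitting each $R$ into its blocks. This represents
$G^{(l)}_{xy}$ as a finite sum of bounded terms. Each term depends only on the variables in a
connected set which contains $x$ and consists of at most $l$ sites of $O$ and some components of $S$.

Choose such a term for each of the $n_2\le n$ factors of $f$, with orders $l_1,\dots,l_{n_2}$. Every
$Q_x$ has mass zero, so the integral of their product vanishes unless the corresponding connected
sets cover $A$. If they do, their union with $X$ is admissible in the definition of $\ell(A)$, and so
$l_1+\dots+l_{n_2}\ge\ell(A)-|S|$. We may therefore discard all smaller orders, and estimate the
remaining ones by \eqref{eq:Gl}:
\[
|I_A|\le C^{|A|}M_A\sum_{l_1+\dots+l_{n_2}\ge\ell(A)-|S|}\ \prod_{i=1}^{n_2}Ce^{-2c\eta^4l_i}
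\le C_{n,L}\,C^{|A|}M_A\,e^{-c\eta^4(\ell(A)-|S|)}~.
\]
Since $|S|\le(D+1)(|A|+2n)$, the lemma follows.
\end{proof}

\section{Application to the conductivity and to level correlations}\label{s:appl}

In this section we assume H1)--H3), and also that $h_{xy}$ and $J_{xy}$ depend only on $x-y$.

The velocity in the first coordinate direction has the kernel $V_{xy}=i(y_1-x_1)H_{xy}$. Following
\cite{KLM}, consider the Hilbert space of translation-covariant random kernels $\mathsf K$ with the
norm given by $\E\sum_x|\mathsf K_{x0}|^2=\E\sum_x|\mathsf K_{0x}|^2$. Left and right multiplication
by the spectral projections of $H$ define two commuting projection-valued measures on this space.
Their joint spectral measure $\mathsf M$ in the vector $V$ is the \emph{current--current correlation
measure}. It is the finite positive measure on $\R^2$ with
\begin{equation}\label{eq:ccc}
\int\frac{d\mathsf M(E_1,E_2)}{(E_1-z_1)(E_2-z_2)}
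=\sum_{x,y,y'}\E\,V_{0x}\,G_{xy}(z_1)\,V_{yy'}\,G_{y'0}(z_2)~.
\end{equation}
At zero temperature and Fermi energy $E_F$, the Kubo formula assigns to a Borel set
$\Omega\subset(0,\infty)$ of frequencies the conductivity
\begin{equation}\label{eq:kubo}
\Sigma_{E_F}(\Omega)=\pi\int_{\{E_2\le E_F<E_1,\ E_1-E_2\in\Omega\}}
\frac{d\mathsf M(E_1,E_2)}{E_1-E_2}~.
\end{equation}
We also consider the eigenvalue counting measure $\mathcal N_\Lambda$ of $H_\Lambda$, where $\Lambda$
is a cube, and the truncated pair correlation
\[
\mathsf R_\Lambda=\frac1{|\Lambda|}\Big(\E[\mathcal N_\Lambda\otimes\mathcal N_\Lambda]
-\E\mathcal N_\Lambda\otimes\E\mathcal N_\Lambda\Big)~.
\]

\begin{thm}\label{thm:appl}
In every dimension and for every band width, the following holds.
\begin{enumerate}
\item On $\{E_1\ne E_2\}$ the measure $\mathsf M$ has a real analytic density. The measure
$\Sigma_{E_F}$ has a density $\sigma(\omega,E_F)$ which is jointly real analytic on
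$(0,\infty)\times\R$.
\item On $\{E_1\ne E_2\}$ the measure $\mathsf R_\Lambda$ has a density. As $\Lambda\uparrow\Z^d$,
this density converges locally uniformly to a real analytic function.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\lambda$ be a finite complex measure on $\R^2$, with double Stieltjes transform
$s(z_1,z_2)$. Its convolution with the Poisson kernel of width $t$ in each variable is
\[
\frac1{(2\pi i)^2}\sum_{\eps_1,\eps_2=\pm1}\eps_1\eps_2\,s(E_1+i\eps_1t,E_2+i\eps_2t)~,
\]
and this converges weakly to $\lambda$ as $t\downarrow0$. Suppose that $s$ continues holomorphically
from each of the four domains $\C^2_\eps$ to a neighbourhood of a real point. Then near that point
$\lambda$ has a real analytic density, given by the same combination of the four continuations.

Each term in \eqref{eq:ccc} is a bounded multiple of the mean of an observable of degree $4$, and it
vanishes unless $x\sim0$ and $y'\sim y$. By \eqref{eq:decay}, near any point with $E_1\neq E_2$ each
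of its four continuations is bounded by $Ce^{-c|y|}$. So the series converges uniformly there, and
$\mathsf M$ has a real analytic density $\mathsf m$ off the diagonal. A change of variables in
\eqref{eq:kubo} gives
\[
\sigma(\omega,E_F)=\pi\int_0^1\mathsf m\big(E_F+t\omega,\ E_F-(1-t)\omega\big)\,dt~.
\]
For $\omega>0$ the integral is taken over a compact segment which does not meet the diagonal. Hence
$\sigma$ is real analytic.

The double Stieltjes transform of $\mathsf R_\Lambda$ is
\[
\frac1{|\Lambda|}\sum_{x,y\in\Lambda}\Big(\langle G_{xx}(z_1)G_{yy}(z_2)\rangle_\Lambda
-\langle G_{xx}(z_1)\rangle_\Lambda\langle G_{yy}(z_2)\rangle_\Lambda\Big)~.
\]
In $U_{r/2}$ the continuation of each summand is bounded by $Ce^{-c|x-y|}$, by \eqref{eq:cluster}. By
\eqref{eq:volume}, it differs from its value for $\Lambda=\Z^d$ by at most
$Ce^{-c\dist(\{x,y\},\Z^d\setminus\Lambda)}$. Translation invariance now shows that each of the four
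continuations converges uniformly in $U_{r/2}$ as $\Lambda\uparrow\Z^d$. This proves the second item.
\end{proof}

\begin{rmk}
By the second item, for intervals $I,I'$ contained in two fixed disjoint compact sets,
\[
\big|\operatorname{Cov}\big(\mathcal N_\Lambda(I),\mathcal N_\Lambda(I')\big)\big|
\le C\,|\Lambda|\,|I|\,|I'|~,
\]
however short the intervals are; here $C$ also depends on the two compact sets. On the scale of the
level spacing the right-hand side is of order $1/|\Lambda|$. Decorrelation estimates at distinct
energies were proved by Klopp \cite{Kl} for the Anderson model in the localised regime. For band
operators, localisation is not needed.
\end{rmk}

\end{document}
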